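\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\Y}{\mathsf{Y}}
\newcommand{\reg}{\mathrm{reg}}

\title{Linearization instability and the homotopy type of the space of
solutions of Einstein's equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

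\begin{document}
\maketitle

\begin{abstract}
We study the global topology of the space of solutions of the Einstein
constraint equations on a closed manifold of dimension at least three, with
no assumption on the mean curvature. For cosmological constant
$\Lambda\ne0$, we prove that the inclusion of the vacuum data into the data
satisfying the dominant energy condition is a weak homotopy equivalence, and
that deleting all linearization unstable solutions does not change the weak
homotopy type. For $\Lambda=0$ the same holds after removing the data that
cannot be deformed, at first order, to the strict energy condition. In vacuum
these are the data with an everywhere causal Killing vector. It follows that,
on every closed manifold, the space of vacuum data is weakly contractible if
$\Lambda<0$, and the space of everywhere expanding vacuum data is weakly
contractible for every $\Lambda$. When gravity is coupled to Yang-Mills or
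higher gauge fields, the expanding solutions have the weak homotopy type of
the solution set of the Gauss constraints alone. The proof converts matter
into gravitational waves, continuously in families that may pass through the
singular points of the solution space.
\end{abstract}

\section{Introduction}\label{sec:intro}
The spatially compact solutions of Einstein's equations form an infinite
dimensional space that is smooth near a solution without Killing vectors and
singular at a solution with them~\cite{FM,Mo,AM}. At a singular point, a
linearized solution can be tangent to exact ones only if its quadratic Taub
charges vanish. Fischer, Marsden, Moncrief and Arms~\cite{FMM,AMM} described
the resulting cones when there is a Cauchy surface of constant mean curvature
(CMC). Khavkine~\cite{Kh} traced these \emph{linearization instabilities} to
a general mechanism, common to all systems with Noether identities: a rigid
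cosymmetry and a cohomology class of spacetime together produce an
obstruction.

These results examine the solution space one neighborhood at a time. They do
not tell us whether it is connected, what its homotopy groups are, or whether
its singular points have any effect on either. For CMC data such questions
can be approached through the conformal method~\cite{Is}. No comparable
parametrization is known for the whole solution space.

In this paper we reduce these questions to questions about an inequality, and
in several cases answer them completely. As is customary, we represent
solutions by their Cauchy data on a closed manifold $\Sigma$, of dimension
$m\ge3$. Let $\V$ be the space of smooth vacuum data with cosmological
constant $\Lambda$, and $\V_\reg\subset\V$ the part without Killing vectors.
Let $\W$ and $\PP$ be the spaces of data that satisfy the dominant energy
condition and its strict version. Our main result (Theorem~\ref{thm:main})
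implies that, for $\Lambda\ne0$, all the inclusions
\begin{equation}\label{eq:chain}
  \V_\reg\subset\V\subset\W\supset\PP
\end{equation}
are weak homotopy equivalences. For $\Lambda=0$ the same is true after
removing from $\V$ the data with an everywhere causal Killing vector, and
from $\W$ their non-vacuum counterparts. In particular, $\V_\reg$ is weakly
equivalent to the open set $\PP$ for every $\Lambda$.

The inequality is much easier to deform than the equation. We deduce that
$\V$ is weakly contractible for $\Lambda<0$, and that the vacuum data with
everywhere positive mean curvature form a weakly contractible space for every
$\Lambda$. Both statements hold for every $\Sigma$. The theorem also covers
gravity coupled to Yang-Mills and higher gauge fields, where it shows that
the gravitational constraints add no topology to the space of expanding
solutions.

The proof uses the quadratic term behind the Taub charges as a tool. A
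gravitational wave of high frequency enters the constraints like null dust,
so a superposition of waves can replace any matter that obeys the strict
energy condition. Varying the wave amplitudes compensates for the cokernel of
the linearized constraints. The main difficulty is to switch the waves on
continuously, in the $C^\infty$ topology, along a family of backgrounds whose
Killing algebras jump. We do so by sending the frequency to infinity as the
amplitude tends to zero. The amplitude is kept smaller than every inverse
power of the frequency, but larger than the linear terms that would otherwise
obstruct the construction.

Section~\ref{sec:geom} defines the spaces of data and relates cosymmetries to
the energy condition. Section~\ref{sec:waves} constructs the waves and
estimates their effect on the constraints. The two theorems of the paper are
proved in Section~\ref{sec:top}. They are applied to vacuum gravity and to
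gauge theories in Section~\ref{sec:ex}, and Section~\ref{sec:discuss}
describes what remains open. A plane wave calculation is left to
Appendix~\ref{sec:plane}.

Let us compare with the closest earlier work. Marques~\cite{Ma} proved that
the asymptotically flat \emph{maximal} vacuum data on $\R^3$ form a path
connected space; see also~\cite{HL}. The space $\PP$ was studied by
Gl\"ockle~\cite{G1,G2}, who found non-trivial homotopy classes in it by index
theory, and $\W$ by Ammann~\& Gl\"ockle~\cite{AG}. The topology of the vacuum
space itself is the subject of a recent preprint of Gicquaud~\&
Gl\"ockle~\cite{GG}, and we claim no priority for the existence of
non-trivial homotopy classes in it. To our knowledge, the
equivalences~\eqref{eq:chain} and the contractibility results are new.

Several ingredients have well known origins. That waves of high frequency act
as null dust goes back to Isaacson and Choquet-Bruhat~\cite{Isa,CB}, and
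underlies Burnett's conjecture~\cite{Bu,HLk}. Touati~\cite{To} constructed
such solutions of the constraints near flat space. For scalar curvature
alone, the freedom to decrease the curvature is due to Lohkamp~\cite{Lo}; see
also~\cite{Wan}. Czimek~\& Rodnianski~\cite{CR} and Mao, Oh~\&
Tao~\cite{MOT} used quadratic terms to adjust the charges that obstruct
gluing. Our notion of improvable data is a first order version of one studied
by Corvino~\& Huang~\cite{CH} and Huang~\& Lee~\cite{HuL}.

\section{Geometry of the constraints}\label{sec:geom}
\subsection{Initial data and sources}\label{sec:data}
Throughout, $\Sigma$ is a closed connected manifold of dimension $m\ge3$.
Gravitational data consist of a Riemannian metric $\gamma$ and a symmetric
covariant $2$-tensor $\pi$. The latter is related to the second fundamental
form $K$ and the mean curvature $H=\tr_\gamma K$ by $\pi=K-H\gamma$. All data
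are smooth and carry the $C^\infty$ topology. We write $E=\R\oplus T^*\Sigma$
for the bundle in which the constraints take values. A section $f=(f^0,f^1)$
of $E$ is \emph{timelike} for $\gamma$ if $f^0>|f^1|_\gamma$ everywhere.

We allow any matter whose energy and momentum involve no derivatives of
$\gamma$. Formally, a \emph{source} is a topological space $\G$ together with
a smooth fiber preserving map
\[
  T_\psi=(T^0_\psi,T^1_\psi)\colon S^2_+T^*\Sigma\to E
\]
for each $\psi\in\G$. Here $S^2_+T^*\Sigma$ is the bundle of positive
definite forms, and $T_\psi$ depends continuously on $\psi$, with all
derivatives, on compact subsets. In applications $\G$ is the set of matter
data that satisfy their own Gauss constraints. \emph{Vacuum} is the case
where $\G$ is a point and $T=(\Lambda,0)$.

Let $\D$ be the space of triples $b=(\gamma,\pi,\psi)$. Variations of $b$
always act on $(\gamma,\pi)$ only. The \emph{constraint map} is
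$C(b)=(\rho,J)$, where
\begin{equation}\label{eq:C}
  \rho=\frac12\Big(R_\gamma+\frac{(\tr\pi)^2}{m-1}-|\pi|^2\Big)
     -T^0_\psi(\gamma),\qquad
  J=\dv_\gamma\pi-T^1_\psi(\gamma).
\end{equation}
We are interested in the subspaces
\[
  \V=\{C=0\},\qquad \W=\{\rho\ge|J|_\gamma\},\qquad \PP=\{\rho>|J|_\gamma\}
\]
of $\D$. Thus $\V$ is the solution space. The data in $\W$ solve the
constraints after the addition of further matter that obeys the dominant
energy condition.

A \emph{side condition} is a subset $\OO\subset\D$ that is the preimage of an
open set under the map $b\mapsto(\gamma,H,\psi)\in C^0\times C^0\times\G$.
The main examples are $\D$ itself and the set $\{H>0\}$ of \emph{expanding}
data.

\subsection{Cosymmetries and improvable data}\label{sec:cosym}
A \emph{cosymmetry} of $b\in\V$ is a pair $(N,\xi)$, consisting of a smooth
function and a smooth vector field, such that
\[
  \int_\Sigma\big(N\dot\rho+\dot J(\xi)\big)\,\dd\mathrm{vol}_\gamma=0
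  \quad\text{for every variation }\dot b,\qquad
  (\dot\rho,\dot J)=DC_b(\dot b).
\]
It is \emph{causal} if $N\ge|\xi|_\gamma$ everywhere. In vacuum, cosymmetries
are the initial data of Killing vectors~\cite{Mo}, which are the rigid
stage-$1$ cosymmetries of~\cite{Kh}. Let $\V_\reg\subset\V$ be the set of
solutions with no non-zero cosymmetry. In vacuum these are exactly the
linearization stable solutions~\cite{FM,AM}.

Let $S\Sigma$ be the compact bundle of oriented tangent directions, and
define a function on it by
\[
  \Theta(b)([X])=\rho+J(X)/|X|_\gamma .
\]
Then $\W=\{\Theta\ge0\}$ and $\PP=\{\Theta>0\}$. We call $b\in\W$
\emph{improvable} if there is a smooth variation $\dot b$ such that
\begin{equation}\label{eq:improve}
  D\Theta_b(\dot b)>0\quad\text{wherever}\quad\Theta(b)=0 .
\end{equation}
Let $\W'$ be the set of improvable data and put $\V'=\V\cap\W'$. Clearly
$\PP\subset\W'$. For $b\in\V$, condition~\eqref{eq:improve} says that
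$DC_b(\dot b)$ is timelike.

\begin{lem}\label{lem:causal}
A solution $b\in\V$ is improvable if and only if it has no non-zero causal
cosymmetry. In particular, $\V_\reg\subset\V'$.
\end{lem}
\begin{proof}
A non-zero causal pair $(N,\xi)$ pairs positively with every timelike
section, so such a cosymmetry excludes improvability.

Conversely, suppose the image of $DC_b$ misses the open convex cone of
timelike sections in $C^0(E)$. By the Hahn-Banach theorem there is a non-zero
measure $(N,\xi)$ that annihilates the image and is non-negative on the cone.
Varying $\pi$ shows that $\mathcal L_\xi\gamma$ equals $N$ times a smooth
tensor. Varying $\gamma$ and taking the trace expresses $\Delta N$ through
$N$, $\xi$ and their first derivatives. Both
$\xi\mapsto\mathcal L_\xi\gamma$ and $\Delta$ have injective symbols, so
$(N,\xi)\in H^s$ implies $(N,\xi)\in H^{s+1}$ for each $s$. Hence $(N,\xi)$
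is smooth. Non-negativity on the cone gives $N\ge|\xi|$.
\end{proof}

\begin{lem}\label{lem:push}
Let $z\mapsto b_z$ be a continuous map from a compact metric space $P$ to
$\W'$. There is a continuous family of variations $\dot b_z$
satisfying~\eqref{eq:improve}, and $b_z+\eps\dot b_z\in\PP$ for all $z$ and
all sufficiently small $\eps>0$, uniformly in $z$.
\end{lem}
\begin{proof}
Since $S\Sigma$ is compact, a variation that satisfies~\eqref{eq:improve} at
$z_0$ satisfies it for all nearby $z$. The condition is convex in $\dot b$,
so a partition of unity on $P$ gives $\dot b_z$. Now
\[
  \Theta(b_z+\eps\dot b_z)
  =\Theta(b_z)+\eps\,D\Theta_{b_z}(\dot b_z)+O(\eps^2)
\]
uniformly on $P\times S\Sigma$. The coefficient of $\eps$ has a positive
lower bound on a neighborhood of the compact zero set of the first term. The
first term is non-negative, and has a positive lower bound outside that
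neighborhood.
\end{proof}

\subsection{Function spaces}\label{sec:spaces}
Fix $\sigma=2/3$. We use the H\"older-Zygmund spaces
\[
  \X=C^{1+\sigma}(E),\qquad \Y=C^{\sigma-1}(E),
\]
and use the same letters for the corresponding norms of other tensors. We
need three standard facts; see~\cite[Chapter~2]{BCD}
and~\cite[Chapter~13]{Ta}.
\begin{enumerate}
\item[(F1)] The inclusion $L^\infty\to\Y$ and differentiation
$C^\sigma\to\Y$ are bounded. Since $2\sigma-1>0$, so is multiplication
$C^\sigma\times\Y\to\Y$.
\item[(F2)] A second order elliptic operator on $E$ with smooth coefficients
is Fredholm from $\X$ to $\Y$, with the same index as on Sobolev spaces. The
usual regularity theorem and Schauder estimates hold.
\item[(F3)] If $a$ and $\theta$ are smooth, $\theta$ is real, and
$\dd\theta\ne0$ on the support of $a$, then as $\lambda\to\infty$
\[
  \|a e^{i\lambda\theta}\|_\Y=O(\lambda^{\sigma-1}),\qquad
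  \int_\Sigma a e^{i\lambda\theta}=O(\lambda^{-\infty}).
\]
\end{enumerate}
Here $O(\lambda^{-\infty})$ means $O(\lambda^{-j})$ for every $j$. For (F3),
write $ae^{i\lambda\theta}=\lambda^{-1}\dv(a'e^{i\lambda\theta})
+\lambda^{-1}a''e^{i\lambda\theta}$ with smooth $a',a''$. The first estimate
follows from (F1) and $\|e^{i\lambda\theta}\|_{C^\sigma}=O(\lambda^\sigma)$,
and the second by iteration. Both are uniform when $a$ is bounded in
$C^\infty$ and $|\dd\theta|$ is bounded below on its support.

\section{Conformal corrections, waves, null dust}\label{sec:waves}
In this section we fix a compact metric space $P$, a continuous family
$b_z\in\D$, $z\in P$, and a continuous family $f_z\in C^\infty(E)$ with $f_z$
timelike for $\gamma_z$. The data $b_z$ need not satisfy any equation. We
usually omit $z$, and all estimates are uniform in it.

\subsection{Conformal corrections}\label{sec:conf}
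Let $v=(h,k)$ be a variation of $(\gamma,\pi)$ with $h$ uniformly small, and
let $w=(\phi,W)$ be a section of $E$. Set
\[
  \hat\gamma=\gamma+h,\qquad
  \hat\pi=\pi+k+(\dv_\gamma W)\gamma-\mathcal L_W\gamma,\qquad
  b(v,w)=(e^{2\phi}\hat\gamma,\;e^{\phi}\hat\pi,\;\psi),
\]
where $W$ is identified with a vector field by $\gamma$. Let $\Phi(v,w)$ be
the pair $(e^{2\phi}\rho,e^{\phi}J)$ evaluated on $b(v,w)$. The conformal
transformation laws give its two components:
\begin{align}
  \Phi^0&=\frac12\Big(R_{\hat\gamma}+\frac{(\tr\hat\pi)^2}{m-1}
     -|\hat\pi|^2\Big)-(m-1)\Delta\phi \notag\\
   &\qquad-\frac{(m-1)(m-2)}{2}|\dd\phi|^2
     -e^{2\phi}T^0_\psi(e^{2\phi}\hat\gamma),\label{eq:Phi0}\\
  \Phi^1&=\dv\hat\pi+(m-1)\hat\pi(\nabla\phi,\cdot)-(\tr\hat\pi)\,\dd\phi
     -e^{\phi}T^1_\psi(e^{2\phi}\hat\gamma).\label{eq:Phi1}
\end{align}
All metric operations here refer to $\hat\gamma$. Write $jw=(w,\del w)$ in
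local coordinates. By inspection,
\begin{equation}\label{eq:struct}
  \Phi(v,w)=C(b+v)+B(x,h)\,\del^2w+q_0(x,h,jw)+q_1(x,h,jw)\cdot(\del h,k),
\end{equation}
where $B$, $q_0$, $q_1$ are smooth and $q_0$, $q_1$ vanish when $jw=0$. The
essential point is that the terms involving $w$ are affine in $(\del h,k)$
and contain neither $\del^2h$ nor $\del k$.

The linearization of $\Phi$ at $(0,0)$ is $Lv+\E w$, where $L=DC_b$. Since
\[
  \dv\big((\dv W)\gamma-\mathcal L_W\gamma\big)=-\Delta W-\mathrm{Ric}(W),
\]
the operator $\E$ equals $(-(m-1)\Delta\phi,-\Delta W)$ up to terms of order
at most one. It may have a kernel and a cokernel, which may jump with $z$.

\begin{lem}\label{lem:A}
There is an operator $\Pi$ of finite rank with smooth kernel, independent of
$z$, such that $\A=\E+\Pi\colon\X\to\Y$ is invertible for every $z$.
\end{lem}
\begin{proof}
Fix a metric on $\Sigma$ and use its connection and $L^2$ product on $E$. The
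principal symbol of $\E$ is a positive scalar on each summand of $E$.
Integration by parts therefore gives
\[
  \langle\E w,w\rangle\ge c\|\nabla w\|^2-c'\|w\|^2,
\]
with $0<c\le1$ and $c'$ independent of $z$. Let $\Pi$ be $\kappa$ times the
projection onto the eigenspaces of $\nabla^*\nabla$ with eigenvalue at most
$\kappa$. Then $\langle\A w,w\rangle\ge(c\kappa-c')\|w\|^2$. For
$\kappa>c'/c$ the operator $\A$ is injective, and it has index zero.
\end{proof}

By compactness of $P$, the inverses $\A^{-1}$ are uniformly bounded. By
elliptic regularity, $(\A^*)^{-1}$ maps any fixed smooth section to a family
that is bounded in $C^\infty$. Let $Z\subset C^\infty(E)$ be the finite
dimensional range of $\Pi$.

\subsection{Superpositions of waves}\label{sec:super}
We decompose $f$, and its small perturbations by elements of $Z$, into
finitely many streams of null dust.

\begin{lem}\label{lem:dust}
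There are a closed ball $Z_0\subset Z$ about $0$, finitely many compact sets
$U_i\subset P\times\Sigma$, smooth functions $\theta_i$ on $\Sigma$,
symmetric $2$-tensors $p_i$, and amplitudes $a_i(z,x,\alpha)$,
$\alpha\in Z_0$, with the following properties.
\begin{enumerate}
\item The $a_i$ and $p_i$ are smooth in $(x,\alpha)$, with all derivatives
continuous in $(z,x,\alpha)$, and $a_i$ vanishes outside $U_i$.
\item On $U_i$ we have $\dd\theta_i\ne0$, $\tr p_i=0$,
$p_i(\nabla\theta_i,\cdot)=0$ and $|p_i|^2=2$. On $U_i\cap U_j$, $i\ne j$, we
have $\dd\theta_i\ne\pm\dd\theta_j$.
\item With $n_i=\dd\theta_i/|\dd\theta_i|$,
\begin{equation}\label{eq:dust}
  \sum_i a_i^2\,(1,n_i)=f-\alpha .
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
Fix $(z_0,x_0)$. There $f^1/f^0$ lies in the open unit ball, hence in the
interior of a simplex whose vertices are unit covectors $n_0,\dots,n_m$. So
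the vectors $(1,n_l)$ form a basis in which $f$ has positive coefficients.
Choose functions $\theta_l$ with $\dd\theta_l(x_0)=n_l$. On a small
neighborhood of $(z_0,x_0)$, the vectors $(1,\dd\theta_l/|\dd\theta_l|)$
remain a basis, and the coefficients $c_l$ of $f-\alpha$ have a positive
lower bound for small $\alpha$. The trace free symmetric tensors transverse
to $\dd\theta_l$ form a bundle of positive rank, because $m\ge3$. So the
$p_l$ exist on a smaller neighborhood.

Cover $P\times\Sigma$ by finitely many such neighborhoods. Choose subordinate
functions $\chi$, continuous in $z$ with values in $C^\infty(\Sigma)$, whose
squares sum to $1$. The amplitudes $\chi\sqrt{c_l}$, relabeled by a single
index $i$, satisfy~\eqref{eq:dust}. Let $U_i$ be the support of the
corresponding $\chi$. Finally, multiply the $\theta_i$ by positive constants
so that $\min_{U_{i+1}}|\dd\theta_{i+1}|>\max_{U_i}|\dd\theta_i|$. This does
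not change the $n_i$.
\end{proof}

For a frequency $\lambda\ge1$, define the variation $v_\alpha=(h,k)$ by
\begin{equation}\label{eq:wave}
  h=\sum_i\frac{2a_i}{\lambda|\dd\theta_i|}\,p_i\sin\lambda\theta_i,\qquad
  k=\sum_i a_i\,p_i\cos\lambda\theta_i .
\end{equation}
In the uniform norm,
\begin{equation}\label{eq:size}
  h=O(\lambda^{-1}),\qquad(\del h,k)=O(1),\qquad(\del^2h,\del k)=O(\lambda).
\end{equation}
By interpolation and (F3),
\begin{equation}\label{eq:weak}
  \|h\|_{C^\sigma}+\|(\del h,k)\|_\Y=O(\lambda^{\sigma-1}).
\end{equation}
The derivatives of $v_\alpha$ with respect to $\alpha$ have the same
form~\eqref{eq:wave} and obey the same bounds.

\subsection{The effect of the waves}\label{sec:effect}
For $0<\tau\le1$, consider the rescaled non-linearity
\[
  \N_\tau(v,w)=\tau^{-2}\big(\Phi(\tau v,\tau w)-C(b)-\tau Lv-\tau\E w\big).
\]
In the next lemma, $o(1)$ denotes a quantity that tends to zero as
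$\lambda\to\infty$, \emph{together with its first derivatives in $\alpha$ and
$w$}, uniformly in $z\in P$, $\tau\in(0,1]$, $\alpha\in Z_0$ and
$\|w\|_\X\le1$. The symbol $O(\lambda^{-\infty})$ is understood in the same
way.

\begin{lem}\label{lem:expand}
\begin{enumerate}
\item[(a)] The section $w_\alpha=-\A^{-1}Lv_\alpha$ satisfies
\[
  w_\alpha=o(1)\ \text{in }\X,\qquad \Pi w_\alpha=O(\lambda^{-\infty}),\qquad
  Lv_\alpha+\E w_\alpha=-\Pi w_\alpha .
\]
\item[(b)] There is a constant $c$ such that
$\|\N_\tau(0,w)\|_\Y\le c\|w\|_\X^2$ and
$\|D_w\N_\tau(0,w)\|\le c\|w\|_\X$.
\item[(c)] In $\Y$ we have
$\N_\tau(v_\alpha,w)=-(f-\alpha)+\N_\tau(0,w)+o(1)$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The terms of $Lv$ that contain $\del^2h$ or $\del k$ are
$\big(\tfrac12(\dv\dv h-\Delta\tr h),\dv k\big)$. Their contributions of size
$\lambda$ vanish, since each $p_i$ is trace free and transverse to
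$\dd\theta_i$. So $Lv_\alpha$ is a finite sum of terms
$ae^{\pm i\lambda\theta_i}$, with $a$ bounded in $C^\infty$ and supported in
$U_i$. By (F3) it is $o(1)$ in $\Y$, which gives the first claim. The
components of $\Pi w_\alpha$ are pairings of $Lv_\alpha$ with sections
$(\A^*)^{-1}e$, for finitely many fixed smooth $e$. So (F3) also gives the
second claim. The third is the definition of $w_\alpha$.

(b) By~\eqref{eq:struct}, $\N_\tau(0,w)$ is $\tau^{-2}$ times the remainder
of the first order Taylor expansion of $q_0(x,0,\tau jw)$ in $jw$. The bounds
therefore hold already in $L^\infty$.

(c) Write $\N_\tau(v,w)=\N_\tau(v,0)+\N_\tau(0,w)+M$.
By~\eqref{eq:struct}, the mixed term is
\begin{align*}
  M={}&\tau^{-1}\big(B(x,\tau h)-B(x,0)\big)\del^2w
    +\tau^{-2}\big(q_0(x,\tau h,\tau jw)-q_0(x,0,\tau jw)\big)\\
   &+\tau^{-1}q_1(x,\tau h,\tau jw)\cdot(\del h,k).
\end{align*}
Since $q_0$ and $q_1$ vanish at $jw=0$, Taylor's formula puts this in the
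form
\[
  M=c_1(x,\tau,h)\,h\;\del^2w
    +c_2(x,\tau,h,jw)\,h\cdot(1,\del h,k)
    +c_3(x,\tau,jw)\cdot(\del h,k),
\]
with coefficients that are smooth up to $\tau=0$. In the first term, $c_1h$
is $O(\lambda^{\sigma-1})$ in $C^\sigma$ and $\del^2w$ is bounded in $\Y$.
The second term is $O(\lambda^{-1})$ in $L^\infty$. In the third, $c_3$ is
bounded in $C^\sigma$ and $(\del h,k)$ is $O(\lambda^{\sigma-1})$ in $\Y$. By
(F1), $M$ tends to zero in $\Y$. Differentiation in $w$ or $\alpha$ produces
terms of the same three types. Hence $M=o(1)$.

It remains to compute $\N_\tau(v_\alpha,0)$. In local coordinates,
\[
  C(b)=A(\gamma)(\del^2\gamma,\del\pi)+Q(\gamma)(\del\gamma,\pi)
     -T_\psi(\gamma),
\]
where $A(\gamma)$ is linear and $Q(\gamma)$ is a quadratic form.
By~\eqref{eq:size},
\begin{equation}\label{eq:quad}
  \N_\tau(v_\alpha,0)=\big(A'(\gamma)h\big)(\del^2h,\del k)
    +Q(\gamma)(\del h,k)+O(\lambda^{-1})
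\end{equation}
in $L^\infty$, uniformly in $\tau$. Substitute~\eqref{eq:wave}. Up to
$O(\lambda^{-1})$, all derivatives fall on the phases. A product of two
different waves oscillates with the phases $\lambda(\theta_i\pm\theta_j)$,
which are non-stationary on its support, so it is $o(1)$ by (F3).

At each point $x$, the product of the $i$-th wave with itself is the
quadratic term of the constraints for a plane wave on the constant background
$(\gamma(x),0)$. By Appendix~\ref{sec:plane}, it equals
\[
  -a_i^2\,(1,n_i)+a_i^2\,(3,-n_i)\cos2\lambda\theta_i .
\]
The oscillating part is again $o(1)$, and the remaining parts sum to
$-(f-\alpha)$ by~\eqref{eq:dust}. Every step can be differentiated in
$\alpha$.
\end{proof}

\section{Topology of the solution space}\label{sec:top}
\subsection{Absorbing timelike sources}\label{sec:absorb}
We can now show that any timelike source can be subtracted from the
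constraints along a continuous path, in families, and whatever the
cosymmetries of the background.

\begin{thm}[Absorption]\label{thm:absorb}
Let $P$ be a compact metric space. Let $b_z\in\D$ and $f_z\in C^\infty(E)$
depend continuously on $z\in P$, with $f_z$ timelike for $\gamma_z$. For
every $\eta>0$ there are continuous maps
\[
  \beta\colon P\times[0,1]\to\D,\qquad
  \varphi\colon P\times[0,1]\to C^\infty(\Sigma),
\]
with $\beta(z,0)=b_z$ and $\varphi(z,0)=0$, that have the following
properties.
\begin{enumerate}
\item[(i)] The constraints $(\rho,J)$ of $\beta(z,\tau)$ satisfy
\[
  (e^{2\varphi}\rho,\;e^{\varphi}J)=C(b_z)-\tau^2f_z .
\]
\item[(ii)] The matter data of $\beta(z,\tau)$ are those of $b_z$. Its metric
and mean curvature are uniformly within $\eta$ of those of $b_z$, and
$|\varphi|<\eta$.
\item[(iii)] If $\tau>0$ and $C(b_z)=\tau^2f_z$, then
$\beta(z,\tau)\in\V_\reg$.
\end{enumerate}
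\end{thm}
\begin{proof}
\emph{The equation.} For $\tau>0$ and an unknown $y\in\X$, put
\begin{equation}\label{eq:ansatz}
  \alpha=\Pi y,\qquad w=w_\alpha+\tau y .
\end{equation}
We take $\beta=b(\tau v_\alpha,\tau w)$, and let $\varphi$ be the scalar
component of $\tau w$. Thus the unknown determines the conformal correction
and also modulates the amplitudes of the waves. Property (i) is the equation
$F(y)=0$, where
\[
  F(y)=\tau^{-2}\big(\Phi(\tau v_\alpha,\tau w)-C(b)\big)+f .
\]
By Lemma~\ref{lem:expand}(a) and (c),
\begin{align*}
  F(y)&=-\tau^{-1}\Pi w_\alpha+\E y-(f-\alpha)+\N_\tau(0,w)+o(1)+f
  =\A y+r(y),\\
  r(y)&=-\tau^{-1}\Pi w_\alpha+\N_\tau(0,w)+o(1).
\end{align*}
Let $\omega(\lambda)=O(\lambda^{-\infty})$ be a bound for $\Pi w_\alpha$ and
its derivative in $\alpha$. Consider a ball $\|y\|_\X\le\delta$ small enough
that $\alpha\in Z_0$ and, for large $\lambda$, $\|w\|_\X\le1$. On this ball
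Lemma~\ref{lem:expand} gives
\begin{equation}\label{eq:r}
  \|r(0)\|_\Y\le\epsilon(\lambda)+c\,\frac{\omega(\lambda)}{\tau},\qquad
  \|Dr(y)\|\le\epsilon(\lambda)+c\,\frac{\omega(\lambda)}{\tau}+c\,\delta ,
\end{equation}
where $\epsilon(\lambda)\to0$, and neither $\epsilon$ nor $c$ depends on $z$,
$\tau$ or $\delta$. Fix $\delta$ so that $c\,\delta\sup_z\|\A^{-1}\|\le1/4$.

\emph{The frequency.} Choose a continuous, strictly decreasing, positive
function $\mu$ on $[1,\infty)$ such that
\[
  \mu(\lambda)\ge\omega(\lambda)^{1/2},\qquad
  \mu(\lambda)=O(\lambda^{-\infty}).
\]
This is possible because $\omega^{1/2}=O(\lambda^{-\infty})$. For a large
$\lambda_0$, define the continuous function
\[
  \lambda(\tau)=
  \begin{cases}
    \mu^{-1}(\tau), & 0<\tau\le\mu(\lambda_0),\\
    \lambda_0, & \mu(\lambda_0)\le\tau\le1 .
  \end{cases}
\]
Then $\lambda(\tau)\ge\lambda_0$ and
\begin{equation}\label{eq:freq}
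  \frac{\omega(\lambda(\tau))}{\tau}\le\mu(\lambda_0),\qquad
  \lim_{\tau\to0}\tau\,\lambda(\tau)^j=0\quad\text{for every }j .
\end{equation}
From now on $\lambda=\lambda(\tau)$.

\emph{The solution.} By~\eqref{eq:r} and~\eqref{eq:freq}, for large
$\lambda_0$ the map $y\mapsto-\A^{-1}r(y)$ sends the $\delta$-ball to itself
and has Lipschitz constant at most $1/2$. Its fixed point $y(z,\tau)$ solves
$F(y)=0$ and is continuous in $\X$ on $P\times(0,1]$. The derivative
$DF\colon\X\to\Y$ is invertible there. Moreover $\|y\|_\X$, and hence
$\|w\|_\X$, tends to zero uniformly as $\lambda_0\to\infty$.

\emph{Smoothness and continuity.} The pair $\bar v=\tau v_\alpha$ is smooth,
and is continuous in $(z,\tau)$ with values in $C^\infty$ for $\tau>0$. Since
$\|v_\alpha\|_{C^j}=O(\lambda^j)$, the limit in~\eqref{eq:freq} shows that
$\bar v$ extends continuously by $0$ to $\tau=0$. Likewise $\bar w=\tau w$
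extends continuously by $0$, with values in $\X$. On the whole compact space
$P\times[0,1]$ we have
\[
  \Phi(\bar v,\bar w)=C(b)-\tau^2f .
\]
By~\eqref{eq:struct} this is a semilinear system for $\bar w$. It is
uniformly elliptic, because $h=O(\lambda_0^{-1})$, and its coefficients are
bounded in $C^\infty$. Its lower order terms depend only on $x$ and
$j\bar w$, so they are bounded in $C^\sigma$. Repeated use of the Schauder
estimates shows that $\bar w$ is smooth and bounded in every $C^j$. Together
with continuity in $\X$, this gives continuity in $C^\infty$. So $\beta$ and
$\varphi$ are continuous, and (i) holds.

\emph{Property (ii).} The metric changes by
$O(\lambda_0^{-1})+O(\|w\|_\X)$. The tensor $k$ is not small, but it is trace
free for $\gamma$, so its trace for $\hat\gamma$ is $O(\lambda_0^{-1})$.
Hence $H=-\tr\pi/(m-1)$ also changes by $O(\lambda_0^{-1})+O(\|w\|_\X)$. It
suffices to take $\lambda_0$ large.

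\emph{Property (iii).} Here $C(\beta)=0$. The map $y\mapsto\beta$ is
differentiable into $C^{1+\sigma}\times C^\sigma$, and by (F1) the map $C$ is
differentiable from there to $\Y$. At a zero of $C$, the derivative $DF$ is
the derivative of the composition, multiplied componentwise by smooth
positive functions. Since $DF$ is onto, $DC_\beta$ maps
$C^{1+\sigma}\times C^\sigma$ onto $\Y$. A cosymmetry is smooth and
annihilates this image, by integration by parts. It therefore vanishes.
\end{proof}

\begin{rem}
Take $P$ to be a point, $b\in\PP$, $f=C(b)$ and $\tau=1$. We find that the
metric and mean curvature of any data in $\PP$ are uniform limits of those of
exact solutions. This is a statement of Burnett type for initial data;
compare~\cite{To}. For topological purposes we also need the parameters and
the continuity at $\tau=0$.
\end{rem}

\subsection{The homotopy equivalence}\label{sec:main}
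We are now in a position to prove the main result.

\begin{thm}\label{thm:main}
Let $\Sigma$ be a closed connected manifold of dimension $m\ge3$. For every
source $(\G,T)$ and every side condition $\OO$, the inclusions
\[
  \V_\reg\cap\OO\;\subset\;\V'\cap\OO\;\subset\;\W'\cap\OO\;\supset\;
  \PP\cap\OO
\]
are weak homotopy equivalences.
\end{thm}
\begin{proof}
An inclusion $\mathcal S\subset\W'\cap\OO$ is a weak equivalence if, for each
$l\ge0$, every map of pairs
\[
  b\colon(D^l,\del D^l)\to(\W'\cap\OO,\mathcal S)
\]
is homotopic, through maps of pairs, to a map into $\mathcal S$. We check
this for each of the three subspaces. The claim for
$\V_\reg\cap\OO\subset\V'\cap\OO$ then follows as well. All deformations
below keep $\psi$ fixed and change $(\gamma,H)$ by an arbitrarily small
amount in $C^0$. By compactness of $D^l$, they can be kept inside $\OO$.

For $\mathcal S=\PP\cap\OO$, use the homotopy $b_z+s\eps\dot b_z$,
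$0\le s\le1$, of Lemma~\ref{lem:push}.

Now let $\mathcal S$ be $\V_\reg\cap\OO$ or $\V'\cap\OO$. After a homotopy
fixing the boundary, we may assume that $b_z$ is constant along radii near
$\del D^l$. Then $C(b_z)=0$ on a collar of the boundary. Put $t(z)=1-|z|$,
with $t=1$ if $l=0$. Take $\dot b_z$ and a small $\eps$ from
Lemma~\ref{lem:push}, and set
\[
  b^1_z=b_z+\eps\,t(z)\,\dot b_z .
\]
Scaling $\eps$ down to $0$ joins $b^1$ to $b$ inside $\W'$, with the boundary
fixed. At interior points $b^1_z\in\PP$, so
\[
  f_z=C(b^1_z)/t(z)
\]
is timelike there. On the collar,
\[
  f_z=\eps\int_0^1DC_{b_z+s\eps t(z)\dot b_z}(\dot b_z)\,\dd s .
\]
Hence $f_z$ extends continuously to the boundary, with value
$\eps\,DC_{b_z}(\dot b_z)$. This is timelike by~\eqref{eq:improve}.

Apply Theorem~\ref{thm:absorb} to the family $(b^1_z,f_z)$ over $P=D^l$, and
consider the homotopy
\[
  (z,s)\mapsto\beta\big(z,\sqrt{s\,t(z)}\big),\qquad0\le s\le1 .
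\]
It starts at $b^1$ and is constant on $\del D^l$. By (i), its constraints are
\[
  (\rho,J)=(1-s)\,t(z)\,\big(e^{-2\varphi}f^0_z,\;e^{-\varphi}f^1_z\big).
\]
The $f_z$ are uniformly timelike. So by (ii), for small $\eta$, the last
factor is timelike for the deformed metric. At interior points the homotopy
therefore lies in $\PP$ for $s<1$, and by (iii) it lies in $\V_\reg$ for
$s=1$. Thus it stays in $\W'\cap\OO$ and ends in $\mathcal S$.
\end{proof}

\subsection{Relation with Taub charges}\label{sec:taub}
Let $b$ be a vacuum solution with a cosymmetry $(N,\xi)$. The pairing of
$(N,\xi)$ with the quadratic term of $C$ is the Taub charge, that is, the
obstruction of~\cite{Kh} integrated over the Cauchy surface. By
Lemma~\ref{lem:expand}, its value on our waves tends to
\[
  -\int_\Sigma\sum_ia_i^2\big(N+n_i(\xi)\big)\,\dd\mathrm{vol}_\gamma .
\]
If $(N,\xi)$ is causal, this has a fixed sign. If there is no causal
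cosymmetry, Lemma~\ref{lem:causal} supplies a timelike $f$ in the image of
$DC_b$, whose charges all vanish. The waves built from $f$ then satisfy every
Taub condition in the limit, and the parameter $\alpha$ varies the charges in
all directions. This explains why causal cosymmetries are the only
instabilities that must be excluded from Theorem~\ref{thm:main}.

\section{Examples}\label{sec:ex}
\subsection{Expanding data}\label{sec:expanding}
\begin{cor}\label{cor:expanding}
For every source, the projection $\V\cap\{H>0\}\to\G$ is a weak homotopy
equivalence. In particular, for every closed $\Sigma$ and every $\Lambda$,
the space of vacuum data with $H>0$ is weakly contractible.
\end{cor}
\begin{proof}
Let $\OO=\{H>0\}$. Replacing $K$ by $K+c\gamma$, with $c\ge0$ constant,
preserves $\OO$ and $J$. It increases $\rho$ by
\[
  (m-1)Hc+\tfrac12m(m-1)c^2 .
\]
So every point of $\W\cap\OO$ is improvable, and by Theorem~\ref{thm:main}
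the inclusion $\V\cap\OO\subset\W\cap\OO$ is a weak equivalence. The same
deformation preserves $\W\cap\OO$ and, for large $c$, carries any compact
subset of $\OO$ into it. Hence $\W\cap\OO\subset\OO$ is also a weak
equivalence.

Finally, $\OO$ is the product of $\G$ with the space of pairs $(\gamma,K)$
that have $H>0$. That space is contractible: move $K$ linearly to $\gamma$,
and then move $\gamma$ linearly to a fixed metric, keeping $K=\gamma$.
\end{proof}

\subsection{Vacuum gravity}\label{sec:vacuum}
Here we indicate the cosmological constant by a subscript. Thus $\PP_0$ is
the space of data that satisfy the usual strict dominant energy condition.

\begin{cor}\label{cor:vacuum}
Let $\Sigma$ be a closed connected manifold of dimension $m\ge3$.
\begin{enumerate}
\item[(a)] For $\Lambda\ne0$, all the inclusions
$\V_{\Lambda,\reg}\subset\V_\Lambda\subset\W_\Lambda\supset\PP_\Lambda$ are
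weak homotopy equivalences.
\item[(b)] For $\Lambda<0$, the space $\V_\Lambda$ is weakly contractible.
\item[(c)] For $\Lambda>0$, the space $\V_\Lambda$ is weakly equivalent to
$\PP_0$.
\item[(d)] For $\Lambda=0$, both the space of vacuum data without Killing
vectors and the space of vacuum data without a non-zero causal cosymmetry are
weakly equivalent to $\PP_0$.
\end{enumerate}
\end{cor}
\begin{proof}
For a constant $c>0$, the scaling $(\gamma,\pi)\mapsto(c^2\gamma,c\pi)$ sends
$\Theta$ to $c^{-2}(\Theta+\Lambda)-\Lambda$. On the zero set of $\Theta$,
the derivative of this at $c=1$ is $-2\Lambda$. So for $\Lambda\ne0$ every
point of $\W_\Lambda$ is improvable, and (a) follows from
Theorem~\ref{thm:main}.

If $\Lambda<0$, scaling with $c\ge1$ preserves $\PP_\Lambda$ and eventually
carries any compact subset of $\D$ into it. So $\PP_\Lambda$ is weakly
equivalent to the convex set $\D$, which gives (b). If $\Lambda>0$, scaling
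with $c\le1$ preserves both spaces $\PP_\Lambda\subset\PP_0$ and eventually
carries any compact subset of $\PP_0$ into $\PP_\Lambda$, which gives (c).
Part (d) is Theorem~\ref{thm:main} together with Lemma~\ref{lem:causal}.
\end{proof}

By (c) and (d), every statement about the homotopy groups of $\PP_0$, such as
those of~\cite{G1,G2}, is also a statement about vacuum solutions, and
conversely. For instance, Corollary~\ref{cor:expanding} and its time reverse
show that the expanding and the contracting solutions each lie in a single
path component of $\V'_\Lambda$. For $\Lambda\ge0$, these correspond to the
components of $\PP_0$ that contain the data $K=\pm c\gamma$ with $c$ large.
If $\Sigma$ carries a metric of positive scalar curvature, the two coincide,
as one sees by letting $c$ pass through $0$. If $\Sigma$ is an enlargeable
spin manifold, such as a torus, Gl\"ockle~\cite{G2} proved that these two
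components of $\PP_0$ are distinct.

The torus also shows that the exclusion in (d) is necessary. Take $\Lambda=0$,
a flat metric $\gamma$ on $T^m$, and $K=s\,(\dd x^1)^2$. These data are
vacuum for all $s\in\R$, expanding for $s>0$ and contracting for $s<0$. The
path thus joins two different components of $\V'_0$ inside $\V_0$. It does so
through the static data $s=0$, which have the causal cosymmetry $(1,0)$. This
linearization instability changes the topology of the solution space.

\subsection{Gauge theories}\label{sec:gauge}
\subsubsection{Yang-Mills and abelian $p$-form fields}
Yang-Mills data on a fixed principal bundle consist of a connection $A$ and
an electric field $\mathsf E$, regarded as a vector density. The Gauss
constraint $\nabla^A_i\mathsf E^i=0$ does not involve $\gamma$, and the
energy and momentum depend on $\gamma$ pointwise. So the solutions of the
Gauss constraint form a source $\G$ in our sense. This space is contractible:
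scale $\mathsf E$ to zero, then contract the affine space of connections. By
Corollary~\ref{cor:expanding}, the space of expanding Einstein-Yang-Mills
data is weakly contractible. The same holds for abelian $p$-form potentials,
for which $\G$ is a vector space.

\subsubsection{Freedman-Townsend $2$-form}
In its first order form, the Freedman-Townsend model~\cite{FT} has the
Lagrangian $\langle B\wedge F_A\rangle+\frac12\langle A\wedge{*}A\rangle$,
where $A$ and $B$ are a $1$-form and a $2$-form on a $4$-manifold, with
values in a semi-simple Lie algebra $\mathfrak g$. The data are the pullbacks
of $A$ and $B$ to $\Sigma$, subject to the constraint $F_A=0$. After the
normal component of $A$ is eliminated, the energy and momentum are quadratic
in $A$ and $\dd_AB$, with coefficients that depend on $\gamma$ pointwise.

Corollary~\ref{cor:expanding} now shows that the expanding solutions of this
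model coupled to gravity have the weak homotopy type of the space of flat
connection forms in $\Omega^1(\Sigma,\mathfrak g)$. For $\Sigma=S^3$ and
$\mathfrak g=\mathfrak{su}(2)$, this is the space of based smooth maps
$S^3\to SU(2)$. It has infinitely many components, labeled by the degree. All
of this topology comes from the constraint of the higher gauge field.

\section{Discussion}\label{sec:discuss}
We have shown that, up to weak homotopy, the Einstein constraint equations on
a closed manifold are equivalent to the strict dominant energy condition. The
only exceptions are the solutions with a causal cosymmetry, and in vacuum
these occur only for $\Lambda=0$. All other gravitational linearization
instabilities can be deleted without changing any homotopy group. In vacuum,
the inclusions~\eqref{eq:chain} are equivariant under the diffeomorphism
group of $\Sigma$. So, in the weakly contractible cases, the homotopy
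quotient of the solution space by this group is weakly equivalent to its
classifying space.

The results have limits. For $\Lambda\ge0$ and mean curvature of arbitrary
sign, we have identified the homotopy type with that of $\PP_0$, but have not
computed the latter. That is a problem about an open inequality, closely tied
to positive scalar curvature~\cite{G1}. For $\Lambda=0$ we have not
determined how the solutions with a causal cosymmetry are attached to the
rest of the solution space. The paths of Theorem~\ref{thm:absorb} are
continuous, but are not claimed to be differentiable at $\tau=0$, so they do
not decide which individual linearized solutions are extendable. Finally, the
proof needs transverse trace free polarizations, so it does not apply when
$m=2$.

\appendix
\section{Plane waves}\label{sec:plane}
We compute the quadratic term used in Lemma~\ref{lem:expand}. The
expression~\eqref{eq:quad} is covariant under linear changes of coordinates.
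We may therefore assume that the constant background is Euclidean and that
$n=\dd x^m$. Consider the data
\[
  \gamma=(\dd x^m)^2+g(x^m),\qquad g=\delta+h,\qquad\pi=k(x^m),
\]
where $h$ and $k$ are trace free symmetric tensors in the first $m-1$
directions. With primes denoting $\del/\del x^m$,
\begin{align*}
  R_\gamma&=-\tr(g^{-1}g'')+\tfrac34\tr\big((g^{-1}g')^2\big)
     -\tfrac14\big(\tr g^{-1}g'\big)^2,\\
  \dv_\gamma\pi&=-\tfrac12\tr(g^{-1}g'g^{-1}k)\,n .
\end{align*}
The terms linear in $(h,k)$ vanish. The quadratic terms of $(\rho,J)$ are
\[
  \Big(\tfrac12\big(h\cdot h''+\tfrac34|h'|^2-|k|^2\big),\;
   -\tfrac12(h'\cdot k)\,n\Big).
\]
For a wave of the form~\eqref{eq:wave} with constant amplitude, write
$s=\lambda\theta$. Since $|p|^2=2$,
\[
  h\cdot h''=-8a^2\sin^2s,\quad|h'|^2=8a^2\cos^2s,\quad
  |k|^2=2a^2\cos^2s,\quad h'\cdot k=4a^2\cos^2s .
\]
The quadratic term is therefore
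\[
  a^2\big(2\cos^2s-4\sin^2s,\;-2\cos^2s\;n\big)
  =-a^2(1,n)+a^2(3,-n)\cos2s .
\]

\end{document}
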